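\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sH}{\mathsf H}
\newcommand{\fS}{\mathfrak S}
\newcommand{\shf}[1]{\mathscr{#1}}
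\newcommand{\bw}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\title[The Optimal Linear Bound]{Syzygies of Arbitrary Polarized Abelian Surfaces:\\ The Optimal Linear Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a complex abelian surface $X$, with $L^2=2d$. We prove that $L$ satisfies Property $N_p$ if $d\geq3p+7$ and every divisor in $|L|$ is numerically $(p+5)$-connected. No assumption is made on the type of $L$, on the Picard number, or on the generality of $X$. Conversely, Property $N_p$ forces $(p+3)$-connectedness and, for primitive $L$, the inequality $d\geq3p+7$. Hence the number of linear steps in the resolution of every primitively polarized abelian surface is determined up to $2$, and it is determined exactly in Picard rank one. We also improve the elliptic-curve criterion of Li--Song--Wang. The proofs use a duality between Hilbert schemes of different numbers of points.
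\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
Green's theorem \cite{Green84} says that a line bundle of degree at least $2g+1+p$ on a curve of genus $g$ satisfies Property $N_p$. Each further unit of degree gives one more linear step in the resolution. On a surface, Reider's theorem \cite{Reider88} suggests that two conditions should replace the degree bound: the self-intersection of the line bundle should be large, and its divisors should not split into two parts that meet in few points.

Let $(X,L)$ be a polarized abelian surface with $L^2=2d$. K\"uronya--Lozovanu \cite{KL19} proved that, for $d\geq\frac52(p+2)^2$, the only obstruction to Property $N_p$ is an elliptic curve of degree at most $p+2$. After work of Ito \cite{Ito18,Ito23} and Rojas \cite{Rojas22}, Li--Song--Wang \cite{LSW26} lowered the bound to $d\geq(p+2)^2+1$ for all $X$ and all $p\geq1$. These bounds are quadratic in $p$. The criterion of Jiang--Pareschi and Caucci \cite{JP20,Caucci20} cannot do better, because the basepoint-freeness threshold is at least $1/\sqrt d$.

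In this paper we find the optimal bound, which is linear, and prove it for special surfaces as well as general ones. Put
\[
\kappa(L)=\min\{A\cdot D: A+D\in|L|,\ A\text{ and }D\text{ effective and nonzero}\},
\]
with $\kappa(L)=\infty$ if all members of $|L|$ are integral. Thus $\kappa(L)\geq k$ means that every divisor in $|L|$ is numerically $k$-connected.

\begin{theorem}\label{thm:main}
Let $(X,L)$ be any polarized complex abelian surface, with $L^2=2d$, and let $p\geq0$.
\begin{itemize}
\item[(1)] If $d\geq3p+7$ and $\kappa(L)\geq p+5$, then $L$ satisfies Property $N_p$.
\item[(2)] If $L$ satisfies Property $N_p$, then $\kappa(L)\geq p+3$. If moreover $L$ is primitive, then $d\geq3p+7$.
\end{itemize}
\end{theorem}

Part~(1) is the main result, and part~(2) measures its sharpness. The inequality $\kappa(L)\geq p+3$ is the usual obstruction coming from secant planes \cite{EGHP05}. The constant $3p+7$ is optimal for every $p$, and the constant $p+5$ is optimal for $p=0$; see Example~\ref{ex:24}.

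\begin{corollary}\label{cor:index}
Let $(X,L)$ be a polarized abelian surface of type $(1,d)$, and let $p\geq0$.
\begin{itemize}
\item[(1)] Put $\mu=\min\{\lceil d/3\rceil,\kappa(L)\}-3$. Then Property $N_p$ holds if $p\leq\mu-2$ and fails if $p>\mu$.
\item[(2)] If $\kappa(L)\geq\lceil d/3\rceil+2$, for instance if $X$ has Picard rank one, then Property $N_p$ holds if and only if $d\geq3p+7$.
\end{itemize}
\end{corollary}

Gross--Popescu \cite[Conjecture~(b)]{GP98} predicted Property $N_p$ for a general surface of type $(1,d)$ whenever $d\geq2p+8\geq10$. By Corollary~\ref{cor:index}, this prediction fails for every $p\geq2$.

A variant of the proof gives the exact condition on elliptic curves. Define $\kappa^+(L)$ in the same way as $\kappa(L)$, but with both $A$ and $D$ ample.

\begin{theorem}\label{thm:elliptic}
Let $(X,L)$ be a polarized abelian surface with $L^2=2d$, and let $p\geq0$. Assume that $d\geq3p+9$ and $\kappa^+(L)\geq p+5$. Then Property $N_p$ holds for $L$ exactly when $L\cdot E\geq p+3$ for all elliptic curves $E\subseteq X$. Both assumptions are satisfied if $d>\frac14(p+6)^2$.
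\end{theorem}

For $p\geq2$ this contains \cite[Theorem~1.2]{LSW26}. The coefficient $\frac14$ cannot be lowered; see Example~\ref{ex:theta}. Our results fall short of a complete classification. The cases left open are listed in Remark~\ref{rem:open}.

\subsection{Outline of the proofs}
Put $n=p+2$, $T=H^1(X,\cO_X)$ and $\Lambda_n=\det L^{[n]}$. Following Voisin \cite{Voisin02}, we translate Property $N_p$ into the vanishing of $H^1(X^{[n]},\Lambda_n\otimes\cT)$, where $\cT=\cO_X^{[n]}/\cO$. The vector bundle $\cN$ with fibers $H^1(X,I_Z)$ is an extension of $T\otimes\cO$ by $\cT$. Since $\dim T=2$, the Buchsbaum--Rim complex reduces the problem to
\begin{equation}\label{eq:goal}
H^{l-2}\big(X^{[n]},\Lambda_n\otimes\bw l\cN\big)=0\qquad\text{for all }l\geq3.
\end{equation}

We prove these vanishings all at once. On $X^{[l]}\times X^{[n]}$, consider the ideal of the pairs of subschemes that meet, and let $\sA_l$ be the cohomology of its twist by $\Lambda_n$, suitably shifted. Projecting to $X^{[n]}$ gives maps $\sA_l\to\sA_{l-1}$ whose fibers compute the groups in \eqref{eq:goal}. Projecting to $X^{[l]}$ identifies the duals of these maps with the raising operator of an $\mathfrak{sl}_2$-module. They are therefore surjective on cohomology when $2l\leq d-n+1$. They are isomorphisms when $l$ exceeds $n+1$, the rank of $\cN$. The two ranges cover every $l$ precisely when $d\geq3n+1=3p+7$. In that case
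\[
h^{-2}(\sA_{d-n-2})=h^{-2}(\sA_2)+\sum_{l\geq3}h^{l-2}\big(\Lambda_n\otimes\bw l\cN\big).
\]

The reflection $l\mapsto d-n-l$ of $\mathfrak{sl}_2$ gives the opposite inequality $h^{-2}(\sA_{d-n-2})\leq h^{-2}(\sA_2)$, and hence \eqref{eq:goal}. This step requires that the subschemes of length $d-n-2$ imposing dependent conditions on $|L|$ have codimension at least $n+3$. We deduce this from $\kappa(L)\geq n+3$ by using the symplectic structure on moduli spaces of sheaves.

For Theorem~\ref{thm:elliptic} we run the same argument on a general curve algebraically equivalent to $L$. Such a curve avoids the dependent subschemes caused by elliptic curves of small degree. For $d\leq3n$, a theorem of Verbitsky shows that \eqref{eq:goal} fails at $l=n+1$, and we show that this produces a nonlinear syzygy.

Several ingredients come from earlier work. We rely throughout on Haiman's theorems \cite{Haiman01,Haiman02}, which were applied to syzygies of surfaces by Agostini \cite{Agostini22}. Lemma~\ref{lem:kernel} is modeled on Arinkin's construction of the Poincar\'e sheaf \cite{Arinkin13}, and a related symmetry in equivariant $K$-theory appears in \cite{Arbesfeld22}. Reductions to higher cohomology of exterior powers, as in \eqref{eq:goal}, occur in \cite{EGHP05,Rathmann16}. The dimension estimate combines Reider's method with Mumford's isotropy argument \cite{Mumford68}.

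\vspace{5pt}
\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:incidence} computes the direct images of the incidence ideal, and Section~\ref{sec:vanishing} deduces the vanishing theorem. Section~\ref{sec:dependent} bounds the loci of dependent subschemes. The main theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:examples} discusses sharpness.

\vspace{5pt}
\noindent\textbf{Conventions.} The ground field is $\mathbb C$. Exterior and symmetric powers of complexes are derived, so that $\Sym^l(\cN[1])=(\bw l\cN)[l]$ for a vector bundle $\cN$. The superscript $\sgn$ denotes the alternating part for a symmetric group. For a complex of vector spaces $\sA$ we write $h^i(\sA)=\dim H^i(\sA)$. Pullbacks along projections are omitted, and a morphism and its product with an identity map are denoted by the same letter.

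\section{Preliminaries}\label{sec:prelim}

\subsection{Syzygies}
Let $(X,L)$ be a polarized abelian surface and put $V=H^0(X,L)$, so that $\dim V=d$. Property $N_p$ means that $\bigoplus_qH^0(L^{\otimes q})$ is a quotient of $\Sym V$ whose ideal has a linear resolution for $p$ steps, beginning with quadrics. When $L$ is globally generated, let $M_L$ be the kernel of $V\otimes\cO_X\to L$. There are exact sequences
\begin{equation}\label{eq:wedge}
0\longrightarrow\bw nM_L\longrightarrow\bw nV\otimes\cO_X\longrightarrow\bw{n-1}M_L\otimes L\longrightarrow0.
\end{equation}
Moreover, $(\bw jM_L)^\vee\simeq\bw{d-1-j}M_L\otimes L$, and $H^0(\bw jM_L)=0$ for $j\geq1$.

\begin{proposition}\label{prop:criterion}
Suppose that $L$ is globally generated and $p\leq d-4$. Then $L$ satisfies Property $N_p$ if and only if $H^1(X,\bw{n-1}M_L\otimes L)=0$ for $2\leq n\leq p+2$.
\end{proposition}

\begin{proof}
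By \cite[Proposition~2.5]{AN10}, Property $N_p$ is equivalent to the vanishing of $H^1(\bw{n-1}M_L\otimes L^{\otimes q})$ for these $n$ and all $q\geq1$. If $q\geq2$, then \eqref{eq:wedge} identifies this group with $H^2(\bw nM_L\otimes L^{\otimes(q-1)})$. The latter is dual to $H^0(\bw{d-1-n}M_L\otimes L^{\otimes(2-q)})$, which is zero.
\end{proof}

\subsection{Hilbert schemes of points}\label{subsec:hilb}
Let $S$ be a smooth connected projective variety of dimension $s\in\{1,2\}$. Let $L$ be a line bundle on $S$ without higher cohomology, and put $V=H^0(S,L)$ and $d=\dim V$. Write $I_l$ for the universal ideal sheaf on $S^{[l]}\times S$. Set
\[
\cO(1)=\det\cO_S^{[l]},\qquad\Lambda_l=\det L^{[l]},\qquad
\cM_l=R\mathrm{pr}_{1*}(I_l\otimes L)=\big[V\otimes\cO\to L^{[l]}\big].
\]
Let $\cZ_l(S)\subseteq S^{[l]}$ be the closed set where $V\otimes\cO\to L^{[l]}$ is not surjective. We call its points \emph{dependent} subschemes. Away from $\cZ_l(S)$, the complex $\cM_l$ is a vector bundle of rank $d-l$ and determinant $\Lambda_l^{-1}$.

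Let $\rho:S^{[l]}\to S^{(l)}$ and $\pi:S^l\to S^{(l)}$ be the natural maps to the symmetric product. Their reduced fiber product is the isospectral Hilbert scheme $\cX_l$, with projections $\psi:\cX_l\to S^{[l]}$ and $\sigma:\cX_l\to S^l$. Put $\cP_l=\psi_*\cO_{\cX_l}$. The nested Hilbert scheme $Y_l=S^{[l-1,l]}$ has projections $f:Y_l\to S^{[l-1]}$ and $g:Y_l\to S^{[l]}$, and a residual point map $r:Y_l\to S$. We use the following facts.
\begin{itemize}
\item[(H1)] The variety $\cX_l$ is normal and Gorenstein, and $\psi$ is finite and flat. One has $\cP_l^{\sgn}=\cO(1)$ and $\omega_{\cX_l}\simeq\psi^*\big(\omega_{S^{[l]}}(-1)\big)\otimes\sgn$ \cite[Theorem~3.1]{Haiman01}.
\item[(H2)] One has $R\sigma_*\cO_{\cX_l}=\cO_{S^l}$, and $R^i\rho_*(\cP_l(1))=0$ for $i>0$ \cite{Haiman02}. It follows that $R\sigma_*\omega_{\cX_l}=\omega_{S^l}$, and that $R\Gamma(U^{[l]},\Lambda_l)=\bw lR\Gamma(U,L)$ for every open set $U\subseteq S$.
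\item[(H3)] The variety $Y_l$ is smooth and equals $\mathbb P(I_{l-1})$. Its tautological line bundle $g^*\cO(1)\otimes f^*\cO(-1)$ has derived direct image $I_{l-1}$ on $S^{[l-1]}\times S$; see \cite{ES98}. Moreover, $Rg_*f^*\cP_{l-1}=\cP_l$ \cite[Section~3.8]{Haiman01}.
\end{itemize}
Haiman's results are stated for the plane. They are \'etale local, and so hold on every smooth surface; see \cite{Scala09}. For a curve, $\rho$ and $\sigma$ are isomorphisms and all these facts are elementary.

\section{The incidence ideal}\label{sec:incidence}
We keep the notation of \S\ref{subsec:hilb}.

\subsection{Two direct images}
Let $\cJ_{l,n}$ be the ideal sheaf of the reduced closed subset
\[
\Delta=\{(W,Z):W\cap Z\neq\emptyset\}\subseteq S^{[l]}\times S^{[n]}.
\]
Its definition is symmetric in the two factors. On $S^l\times S^{[n]}$, let $\cI_{l,n}$ be the tensor product of the $l$ pullbacks of $I_n$. The universal subscheme is flat over $S^{[n]}$, so $\cI_{l,n}$ is an ideal sheaf and coincides with the derived tensor product.

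\begin{lemma}\label{lem:kernel}
One has $(\psi_*L\sigma^*\cI_{l,n})^{\sgn}=\cJ_{l,n}\otimes\cO_{S^{[l]}}(1)$.
\end{lemma}

\begin{proof}
If $S$ is a curve, then $\Delta$ is a Cartier divisor and $\cI_{l,n}=\psi^*\cJ_{l,n}$, so the assertion follows from (H1). Let $S$ be a surface, and write the left-hand side as $\cJ'\otimes\cO_{S^{[l]}}(1)$. The complex $\cJ'$ has a natural map to $\cO$, which is an isomorphism outside $\Delta$.

For $(W,Z)\in\Delta$, let $j$ and $j'$ be the lengths of the parts of $W$ and $Z$ supported at their common points. The punctual Hilbert scheme of length $k$ is irreducible of dimension $k-1$, and its general member is curvilinear \cite{Briancon77}. Hence the stratum $\Delta_{j,j'}$ with given $j,j'\geq1$ has codimension $j+j'$.

The sheaf $I_n$ has projective dimension at most one, and $\psi$ is finite and flat. At a scheme-theoretic point $\zeta\in\Delta_{j,j'}$, the complex $\cJ'$ is therefore represented by free modules in degrees $[-j,0]$, while $\dim\cO_\zeta\geq j+j'$. The acyclicity lemma shows that $\cJ'$ is a sheaf, and the Auslander--Buchsbaum formula gives
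\[
\operatorname{depth}\cJ'_\zeta\geq\dim\cO_\zeta-j\geq j'.
\]
Thus $\cJ'$ is an ideal sheaf, and each associated point of $\cO/\cJ'$ is the generic point of some $\Delta_{j,1}$. It suffices to prove that $\cJ'=\cJ_{l,n}$ near these points.

There we may disregard the other points of $W$ and $Z$, and choose local coordinates in which $Z=(a,b)$ and $I_W=(F(x),y-G(x))$, with $F$ monic of degree $j$. The cover $\psi$ is obtained by factoring $F=\prod_i(x-x_i)$. Put $t_i=x_i-a$ and $u=G(a)-b$. Then
\[
\cJ_{l,n}=(u,\,t_1\cdots t_j),\qquad\sigma^*\cI_{l,n}=\prod_i(t_i,u).
\]
The alternating functions are the symmetric multiples of $\vartheta=\prod_{i<k}(t_i-t_k)$. Each monomial of $\vartheta$ is divisible by all but one of the $t_i$. Hence both $u\vartheta$ and $t_1\cdots t_j\vartheta$ lie in $\prod_i(t_i,u)$. Conversely, suppose that $\phi$ is symmetric and that $\phi\vartheta$ lies in this product. The prime ideal $(t_1,u)$ does not contain $\vartheta$, so it contains $\phi$. Therefore $\phi$ vanishes on $\Delta$.
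\end{proof}

On $S^{[n]}$, put $\cK=R\mathrm{pr}_{1*}(I_n\otimes\omega_S)[s]$.

\begin{proposition}\label{prop:images}
The following hold on $S^{[l]}$, on $S^{(l)}\times S^{[n]}$, and on $S^{[n]}$, respectively:
\begin{align}
R\mathrm{pr}_{1*}(\cJ_{l,n}\otimes\Lambda_n)&\simeq\bw n\cM_l,\label{eq:image1}\\
R\rho_*(\cJ_{l,n}\otimes\omega_{S^{[l]}})&\simeq\big(\pi_*(\cI_{l,n}\otimes\omega_{S^l})\big)^{\fS_l},\label{eq:image2}\\
R\mathrm{pr}_{2*}(\cJ_{l,n}\otimes\omega_{S^{[l]}})[sl]&\simeq\Sym^l\cK.\label{eq:image3}
\end{align}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:kernel} with the factors exchanged. By (H2) and the K\"unneth formula, the left-hand side of \eqref{eq:image1} is $(\cM_l^{\otimes n})^{\sgn}=\bw n\cM_l$.

By Lemma~\ref{lem:kernel} and (H1), the sheaf $\cJ_{l,n}\otimes\omega_{S^{[l]}}$ is the invariant part of $\psi_*(L\sigma^*\cI_{l,n}\otimes\omega_{\cX_l})$. Since $R\sigma_*\omega_{\cX_l}=\omega_{S^l}$, this gives \eqref{eq:image2}. Finally, $\omega_{S^l}[sl]\simeq(\omega_S[s])^{\boxtimes l}$ equivariantly, so the K\"unneth formula gives \eqref{eq:image3}.
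\end{proof}

\subsection{An $\mathfrak{sl}_2$-action}
Fix an integer $e\geq1$. For $0\leq l\leq e$, let $\cB_l$ be the sheaf on $S^{(e)}$ formed by the sections of $L^{\boxtimes e}$ that vanish on all diagonals of $S^e$ and are alternating under $\fS_l\times\fS_{e-l}$. Clearly $\cB_l\simeq\cB_{e-l}$. Antisymmetrization over $\fS_l$ defines a map $\cB_{l-1}\to\cB_l$.

\begin{lemma}\label{lem:sl2}
If $2l\leq e+1$, then $H^v(\cB_{l-1})\to H^v(\cB_l)$ is injective for every $v$.
\end{lemma}

\begin{proof}
Let $J$ be the ideal of the reduced union of the diagonals, and put $H=H^v(S^e,J\otimes L^{\boxtimes e})\otimes\sgn$. Then $H^v(\cB_l)=H^{\fS_l\times\fS_{e-l}}$ is the space of weight $2l-e$ in the finite-dimensional $\mathfrak{sl}_2$-module $\big(H\otimes(\mathbb C^2)^{\otimes e}\big)^{\fS_e}$. Our map is a nonzero multiple of the raising operator, which is injective on negative weights.
\end{proof}

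\begin{proposition}\label{prop:B}
Let $l+m=e$. On $S^{[l]}\times S^{(m)}$, consider the sheaf
\[
\mathcal G_{l,m}=\Lambda_l\otimes\big(\pi_*(\cI_{m,l}\otimes L^{\boxtimes m})\big)^{\sgn}.
\]
Its derived direct image on $S^{(e)}$ is $\cB_l$. Consequently,
\[
H^v\big(S^{[l]},\Lambda_l\otimes\bw m\cM_l\big)\simeq H^v(\cB_l)\qquad\text{for all }v.
\]
\end{proposition}

\begin{proof}
The derived direct image of $\mathcal G_{l,m}$ on $S^{[l]}$ is $\Lambda_l\otimes\bw m\cM_l$, so only the first assertion needs proof. The sets $U^{(e)}$, with $U\subseteq S$ affine, cover $S^{(e)}$. Fix such a $U$, put $R=H^0(U,L)$, and let $\cR_l$ be the kernel of the surjection $R\otimes\cO\to L^{[l]}$ on $U^{[l]}$. We have to compute the cohomology of $\Lambda_l\otimes\bw m\cR_l$.

By (H2), its sections are the elements of $\bw lR\otimes\bw mR$ with values in the subbundle $\Lambda_l\otimes\bw m\cR_l$. This condition can be tested at reduced subschemes. It says that the element vanishes whenever one of the first $l$ points equals one of the last $m$. So these are the sections of $\cB_l$.

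For the higher cohomology we prove, by induction on $m$, the stronger statement
\begin{equation}\label{eq:localvanishing}
H^i\big(U^{[l]},\cP_l\otimes\Lambda_l\otimes\bw m\cR_l\big)=0\qquad\text{for all }i>0\text{ and all }l.
\end{equation}
The case $m=0$ is (H2). On $U^{[l,l+1]}$ there is an exact sequence
\[
0\longrightarrow g^*\cR_{l+1}\longrightarrow f^*\cR_l\longrightarrow\mathcal L\longrightarrow0,\qquad\mathcal L=g^*\Lambda_{l+1}\otimes f^*\Lambda_l^{-1},
\]
and $Rf_*\mathcal L=\cR_l$ by (H3). The sequence gives a contraction map
\begin{equation}\label{eq:contraction}
f^*\bw m\cR_l\longrightarrow g^*\bw{m-1}\cR_{l+1}\otimes\mathcal L.
\end{equation}
The resulting composition
\[
\bw m\cR_l\longrightarrow Rf_*\big(g^*\bw{m-1}\cR_{l+1}\otimes\mathcal L\big)\longrightarrow\bw{m-1}\cR_l\otimes\cR_l\longrightarrow\bw m\cR_l
\]
is multiplication by $m$. Hence the group in \eqref{eq:localvanishing} is a direct summand of
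\[
H^i\big(U^{[l,l+1]},f^*\cP_l\otimes g^*(\Lambda_{l+1}\otimes\bw{m-1}\cR_{l+1})\big).
\]
By (H3), this is the group \eqref{eq:localvanishing} for the pair $(l+1,m-1)$, which vanishes by induction.
\end{proof}

\section{A vanishing theorem on the Hilbert scheme}\label{sec:vanishing}
Fix $n$ with $2\leq n<d$, and put $e=d-n$. In this section $S$ is either an abelian surface, or a curve on which every divisor of degree $n$ imposes independent conditions on $|\omega_S|$. In both cases the trace map of $S$ gives a triangle
\[
\cN[1]\longrightarrow\cK\longrightarrow\cO_{S^{[n]}},
\]
where $\cN$ is the vector bundle with fibers $H^{s-1}(S,I_Z\otimes\omega_S)$. For an abelian surface, $\cN$ has rank $n+1$. Define
\[
\sH^j(l)=H^j\big(S^{[n]},\Lambda_n\otimes\bw l\cN\big),\qquad
\sA_l=R\Gamma\big(S^{[l]}\times S^{[n]},\cJ_{l,n}\otimes\omega_{S^{[l]}}\otimes\Lambda_n\big)[sl].
\]
Proposition~\ref{prop:images} and Serre duality give two descriptions of $\sA_l$:
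\begin{equation}\label{eq:two}
\sA_l\simeq R\Gamma\big(S^{[n]},\Lambda_n\otimes\Sym^l\cK\big),\qquad
H^{-v}(\sA_l)^\vee\simeq H^v\big(S^{[l]},(\bw n\cM_l)^\vee\big).
\end{equation}
In particular, $\sA_0=\bw nV$. Contraction with $\cK\to\cO$ is a map $\partial:\Sym^l\cK\to\Sym^{l-1}\cK$. In characteristic zero its fiber is $\Sym^l(\cN[1])=(\bw l\cN)[l]$. We obtain long exact sequences
\begin{equation}\label{eq:les}
\cdots\longrightarrow\sH^{l-v}(l)\longrightarrow H^{-v}(\sA_l)\overset{\partial}{\longrightarrow}H^{-v}(\sA_{l-1})\longrightarrow\sH^{l-v+1}(l)\longrightarrow\cdots.
\end{equation}

\subsection{Surjectivity of $\partial$}

\begin{proposition}\label{prop:surjective}
Suppose that $\cZ_l(S)=\emptyset$ and $2\leq2l\leq e+1$. Then the map $\partial:H^{-v}(\sA_l)\to H^{-v}(\sA_{l-1})$ is surjective for every $v$.
\end{proposition}

\begin{proof}
Both $\cM_l$ and $\cM_{l-1}$ are vector bundles, and $g^*\cM_l\subset f^*\cM_{l-1}$ is a subbundle of corank one on $Y_l$. Let $x$ be the composition
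\begin{multline*}
H^v\big(S^{[l-1]},\bw n\cM_{l-1}^\vee\big)\longrightarrow H^v\big(Y_l,f^*\bw n\cM_{l-1}^\vee\big)\\
\longrightarrow H^v\big(Y_l,g^*\bw n\cM_l^\vee\big)\longrightarrow H^v\big(S^{[l]},\bw n\cM_l^\vee\big),
\end{multline*}
where the last arrow is the trace of the generically finite map $g$.

\emph{Step 1: up to a nonzero scalar, $x$ is dual to $\partial$.}
The Serre dual of $x$ consists of four operations: pull back top forms along $g$; apply $g^*\bw n\cM_l\to f^*\bw n\cM_{l-1}$; take the trace along $(f,r):Y_l\to S^{[l-1]}\times S$; take the trace along $S$.

By Lemma~\ref{lem:kernel} with the factors exchanged, the inclusion $g^*I_l\subset f^*I_{l-1}$ induces a morphism $Lg^*\cJ_{l,n}\to Lf^*\cJ_{l-1,n}$ on $Y_l\times S^{[n]}$. It is the identity away from the incidence locus, and under \eqref{eq:image1} it gives the second operation. Hence the first three operations are induced by a morphism in the derived category of $S^{(l)}\times S^{[n]}$. By \eqref{eq:image2}, this morphism has the form
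\[
\big(\pi_*(\cI_{l,n}\otimes\omega_{S^l})\big)^{\fS_l}\longrightarrow\big(\pi_*(\cI_{l-1,n}\otimes\omega_{S^l})\big)^{\fS_{l-1}}.
\]
Both sides are torsion-free sheaves. The morphism is the natural inclusion where all $l+n$ points are distinct, so it is the inclusion everywhere. Its direct image on $S^{[n]}$, shifted by $sl$, is the natural map
\[
(\cK^{\otimes l})^{\fS_l}\longrightarrow(\cK^{\otimes(l-1)})^{\fS_{l-1}}\otimes R\Gamma(S,\omega_S)[s].
\]
Composing with the trace of $S$ gives a nonzero multiple of $\partial$.

\emph{Step 2: $x$ is injective.}
Put $m=e-l$. The bundle $\cM_l$ has rank $n+m$, so
\[
\bw n\cM_{l-1}^\vee\simeq\Lambda_{l-1}\otimes\bw{m+1}\cM_{l-1},\qquad
\bw n\cM_l^\vee\simeq\Lambda_l\otimes\bw m\cM_l.
\]
Under these isomorphisms, the middle arrow of $x$ is, up to sign, the contraction with the quotient line bundle $f^*\cM_{l-1}/g^*\cM_l$. The local contractions \eqref{eq:contraction} glue to a map $f^*\mathcal G_{l-1,m+1}\to\iota_*g^*\mathcal G_{l,m}$, where $\iota:Y_l\times S^{(m)}\to Y_l\times S^{(m+1)}$ adds the residual point. The direct image of this map on $Y_l$ induces the middle arrow.

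Thus all three arrows of $x$ are induced by morphisms over $S^{(e)}$. By Proposition~\ref{prop:B}, the map $x$ comes from a morphism of torsion-free sheaves $\cB_{l-1}\to\cB_l$. Over the locus of $e$ distinct points, this morphism is the signed sum over the $l$ ways of choosing the residual point among the first $l$ points. It is therefore a nonzero multiple of antisymmetrization, and Lemma~\ref{lem:sl2} applies.
\end{proof}

\subsection{The reflection}

\begin{proposition}\label{prop:reflection}
Let $0\leq v\leq e$. If $\cZ_v(S)=\emptyset$ and $\codim\cZ_{e-v}(S)>n+v$, then
\[
h^{-v}(\sA_{e-v})\leq h^{-v}(\sA_v).
\]
\end{proposition}

\begin{proof}
Put $m=e-v$ and $\cZ=\cZ_m(S)$. On $S^{[m]}$, consider the complexes of vector bundles
\[
\mathcal F=(\bw n\cM_m)^\vee,\qquad\mathcal F'=\Lambda_m\otimes\bw v\cM_m.
\]
They lie in degrees $[-n,0]$ and $[0,v]$, respectively. Between their terms of degree zero there is the map
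\[
\bw nV^\vee\otimes\cO\simeq\bw{m+v}V\otimes\cO\longrightarrow\bw mV\otimes\bw vV\otimes\cO\longrightarrow\Lambda_m\otimes\bw vV.
\]
Outside $\cZ$, the bundle $\cM_m$ has rank $n+v$, and this map induces the usual isomorphism $\bw n\cM_m^\vee\simeq\Lambda_m\otimes\bw v\cM_m$. Its compositions with the adjacent differentials vanish generically, hence everywhere. So it is a chain map $\mathcal F\to\mathcal F'$, and a quasi-isomorphism outside $\cZ$.

Since $S^{[m]}$ is smooth, $H^i_{\cZ}(\mathcal F)=0$ for $i<\codim\cZ-n$, and in particular for $i=v$. Restriction to the complement of $\cZ$ is therefore injective on $H^v(\mathcal F)$. This restriction factors through $H^v(\mathcal F')$. Proposition~\ref{prop:B} now gives
\[
H^v(\mathcal F)\hookrightarrow H^v(\mathcal F')\simeq H^v(\cB_m)\simeq H^v(\cB_v)\simeq H^v\big(S^{[v]},\Lambda_v\otimes\bw m\cM_v\big).
\]
As $\cZ_v(S)=\emptyset$, we have $\Lambda_v\otimes\bw m\cM_v\simeq\bw n\cM_v^\vee$. The inequality follows from \eqref{eq:two}.
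\end{proof}

\begin{theorem}\label{thm:vanishing}
Put $t=n+1$ if $S$ is a surface, and $t=n+2$ if $S$ is a curve. Suppose that
\[
d\geq n+2t-1,\qquad\cZ_t(S)=\emptyset,\qquad\codim\cZ_{d-n-2}(S)\geq n+3.
\]
Then $\sH^{l-2}(l)=0$ for all $l\geq3$. Consequently, if $T$ is a two-dimensional vector space and $\cT$ is the kernel of a surjection $\cN\to T\otimes\cO$, then $H^1(S^{[n]},\Lambda_n\otimes\cT)=0$.
\end{theorem}

\begin{proof}
Let $l>t$. For a surface, $\bw l\cN=0$. For a curve, $l-2>\dim S^{[n]}$. In both cases $\sH^j(l)=0$ for $j\geq l-2$, so \eqref{eq:les} gives $H^{-2}(\sA_l)\simeq H^{-2}(\sA_{l-1})$.

For $l\leq t$ we have $2l\leq e+1$ and $\cZ_l(S)=\emptyset$. By Proposition~\ref{prop:surjective}, the sequence \eqref{eq:les} then breaks into short exact sequences. Since $e-2\geq2t-3\geq t$, we obtain
\[
h^{-2}(\sA_{e-2})=h^{-2}(\sA_t)=h^{-2}(\sA_2)+\sum_{l=3}^t\dim\sH^{l-2}(l).
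\]
Proposition~\ref{prop:reflection} with $v=2$ shows that the sum is zero.

For the last assertion, trivialize $\det T$. The Buchsbaum--Rim complex \cite[Appendix~A2.6]{Eisenbud95} is a resolution
\[
\cdots\longrightarrow\bw5\cN\otimes\Sym^2T^\vee\longrightarrow\bw4\cN\otimes T^\vee\longrightarrow\bw3\cN\longrightarrow\cT\longrightarrow0.
\]
Hence $H^1(\Lambda_n\otimes\cT)$ vanishes, because $\sH^{i+1}(i+3)=0$ for all $i\geq0$.
\end{proof}

\section{Dependent subschemes}\label{sec:dependent}
We now check the hypotheses of Theorem~\ref{thm:vanishing}. Let $(X,L)$ be a polarized abelian surface and put $\widehat X=\Pic^0(X)$. By Mukai \cite{Mukai84}, the moduli space of simple sheaves on $X$ with Chern character $(a,D,u)$ is smooth and symplectic of dimension $D^2-2au+2$.

\begin{lemma}\label{lem:isotropic}
Let $B$ be a smooth variety, and let $\shf F_1,\ldots,\shf F_k$ be $B$-flat families of simple sheaves on $X$, with moduli spaces $\mathfrak M_1,\ldots,\mathfrak M_k$. Suppose that $\sum_i\pm[\shf F_i]=0$ in $K_0(X\times B)$. Then the image of $B$ in $\prod_i\mathfrak M_i$ has dimension at most $\frac12\sum_i\dim\mathfrak M_i$.
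\end{lemma}

\begin{proof}
We may assume that $B$ is affine. Up to a universal nonzero constant, the pullback to $B$ of the symplectic form $\tau_i$ of $\mathfrak M_i$ is the component of $\mathrm{ch}_2(\shf F_i)$ in $H^0(\Omega_B^2)\otimes H^2(\cO_X)$; see \cite[Chapter~10]{HL10}. The Chern character is additive, so the image of $B$ is isotropic for the symplectic form $\sum_i\pm\tau_i$.
\end{proof}

\subsection{Dependent subschemes of the surface}
If $W\in\cZ_m(X)$, then $H^1(L\otimes I_W)\neq0$. Serre duality gives a non-split extension
\begin{equation}\label{eq:serre}
0\longrightarrow\cO_X\longrightarrow\shf E\longrightarrow L\otimes I_W\longrightarrow0.
\end{equation}
The sheaf $\shf E$ is torsion-free, with Chern character $(2,L,d-m)$.

\begin{lemma}\label{lem:nonsimple}
If $\shf E$ is simple, then $2m\geq d$. Otherwise there is an exact sequence
\begin{equation}\label{eq:filtration}
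0\longrightarrow I_{W_1}(A)\longrightarrow\shf E\longrightarrow I_{W_2}(D)\longrightarrow0,
\end{equation}
where $A$ and $D$ are nonzero effective divisors with $A+D\in|L|$ and $D^2\leq A^2$. The composition $\cO_X\to\shf E\to\cO_X(D)$ is the equation of $D$, and the finite schemes $W_1,W_2$ have total length $m-A\cdot D$.
\end{lemma}

\begin{proof}
If $\shf E$ is simple, then $\operatorname{Ext}^1(\shf E,\shf E)$ has dimension $4m-2d+2$ and contains $H^1(\cO_X)$. This gives $2m\geq d$.

Otherwise $\shf E$ has an endomorphism $\varphi$ of generic rank one. Its kernel and image give a sequence \eqref{eq:filtration}, for some divisors $A$ and $D$. Consider the composition $\tau:\cO_X\to I_{W_2}(D)$. If $\tau=0$, then $\operatorname{im}\varphi\simeq L\otimes I_W$. Since $\Hom(L\otimes I_W,\cO_X)=0$, the inclusion $\operatorname{im}\varphi\subset\shf E$ would split \eqref{eq:serre}. If $\tau$ were an isomorphism, it would also split \eqref{eq:serre}. So we may take for $D$ the zero divisor of $\tau$, and $D\neq0$.

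If $\varphi^2=0$, then $\operatorname{im}\varphi\subseteq\ker\varphi$. Hence $A-D$ may be taken effective, and $A^2-D^2=L\cdot(A-D)\geq0$. If $\varphi^2\neq0$, then $\shf E=\ker\varphi\oplus\operatorname{im}\varphi$. The preceding argument applies to both summands, and we order them so that $D^2\leq A^2$. The assertion about lengths follows from $c_2(\shf E)=m$.
\end{proof}

\begin{proposition}\label{prop:codimX}
For every $m$, one has $\codim\cZ_m(X)\geq\min\{d-m+1,\kappa(L)\}$. Moreover, $\cZ_m(X)=\emptyset$ if $m<\min\{d/2,\kappa(L)\}$.
\end{proposition}

\begin{proof}
The second assertion is immediate from Lemma~\ref{lem:nonsimple}; compare \cite{Terakawa98}.

Let $Z$ be a component of $\cZ_m(X)$. Carry out the constructions above at its geometric generic point and spread them out. We obtain a smooth variety $B$ dominating $Z$ and a flat family of extensions \eqref{eq:serre} over $B$. Either all the sheaves $\shf E$ are simple, or there is also a flat family of sequences \eqref{eq:filtration}.

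Enlarge the base to $B\times X\times\widehat X$ by applying $\shf F\mapsto t_x^*\shf F\otimes\beta$ to all these sheaves. The transform of the pair $(L\otimes I_W,\cO_X)$ determines $\beta$. Since $L$ is ample, its determinant then fixes $x$ up to finitely many choices. So these pairs form a family of dimension $\dim Z+4$.

If $\shf E$ is simple, we apply Lemma~\ref{lem:isotropic} to $L\otimes I_W$, $\cO_X$ and $\shf E$. This gives
\[
\dim Z+4\leq(m+1)+1+(2m-d+1),
\]
that is, $\codim Z\geq d-m+1$. Otherwise we apply it to $L\otimes I_W$, $\cO_X$ and the outer terms of \eqref{eq:filtration}. This gives
\[
\dim Z+4\leq(m+1)+1+(m-A\cdot D+2),
\]
that is, $\codim Z\geq A\cdot D\geq\kappa(L)$.
\end{proof}

\subsection{Dependent divisors on a general curve}
Let $C\in|L\otimes\alpha|$ be smooth, with $\alpha\in\widehat X$ nontrivial. Then $C$ has genus $d+1$. The line bundle $L(-C)=\alpha^{-1}$ is acyclic, so $H^0(C,L)=V$ and $H^1(C,L)=0$. Hence $\cZ_m(C)=C^{[m]}\cap\cZ_m(X)$. By Serre duality, a divisor $W$ on $C$ is dependent if and only if $\alpha\otimes\cO_C(W)$ is effective. When $L$ is very ample, these curves form an irreducible family of dimension $d+1$.

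\begin{proposition}\label{prop:codimC}
Suppose that $L$ is very ample, that $\kappa^+(L)\geq n+3$, and that $L\cdot E\geq n+1$ for all elliptic curves $E\subseteq X$, where $n\geq2$. For a general curve $C$ as above and all $m\leq d-n-2$, one has $\codim\cZ_m(C)\geq n+3$.
\end{proposition}

\begin{proof}
\emph{Step 1: if $W\in\cZ_m(C)$ gives a sequence \eqref{eq:filtration}, then $A\cdot D\geq n+3$.}
Suppose that $A\cdot D\leq n+2$. Then $D^2=0$, so $D$ is numerically a multiple of an elliptic curve. Since $L\cdot D=A\cdot D<2(n+1)$, the divisor $D$ is itself an elliptic curve. Dividing \eqref{eq:filtration} by $\cO_X$ gives a generically surjective map $L\otimes I_W\to\cO_D(D)\simeq\cO_D$. As $C\neq D$, this map is nonzero on the subsheaf $L(-C)=\alpha^{-1}$. Therefore $\alpha|_D$ is trivial. Up to translation there are finitely many elliptic curves of bounded degree, so this does not happen for general $\alpha$.

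\emph{Step 2: the image $\Sigma_m$ of $\cZ_m(C)$ in $\Pic^m(C)$ has dimension at most $m-n-3$.}
Suppose that $\Sigma_m$ is nonempty. As $C$ and $W$ vary, the simple sheaves $\shf Q=L|_C(-W)$ on $X$ form a family of dimension $d+1+\dim\Sigma_m$. They satisfy
\[
[\shf Q]+[\alpha^{-1}]+[\cO_X]=[\shf E].
\]
Act by $X\times\widehat X$ as in the proof of Proposition~\ref{prop:codimX}. Since $\det\shf Q\otimes\alpha^{-1}=L$, the dimension of the family of triples $(\shf Q,\alpha^{-1},\cO_X)$ again increases by $4$. The moduli space of $\shf Q$ has dimension $2d+2$. Lemma~\ref{lem:isotropic} gives
\[
\dim\Sigma_m+4\leq2+(2m-d+1)\qquad\text{or}\qquad\dim\Sigma_m+4\leq2+(m-A\cdot D+2),
\]
according to whether $\shf E$ is simple or not. Each inequality implies the claim.

\emph{Step 3: conclusion.}
We argue by induction on $m$, the case $m=0$ being trivial. Let $Z$ be a component of $\cZ_m(C)$. Let $\Sigma$ be its image in $\Pic^m(C)$, of dimension $a$, and let $\mathbb P^b$ be the general fiber of $Z\to\Sigma$. If $b=0$, Step~2 applies. Suppose that $b\geq1$. It is enough to show that $\dim\cZ_{m-1}(C)\geq a+b-1$.

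Choose an irreducible family of pairs $(N,x)\in\Sigma\times C$ which dominates $\Sigma$ and for which $\alpha\otimes N(-x)$ is effective. The line bundles $N_0=N(-x)$ have at least $b$ sections, and $|N_0|\subseteq\cZ_{m-1}(C)$. If they form a family of dimension at least $a$, we are done. Otherwise they form a family of dimension $a-1$, and a general member satisfies $h^0(N_0(x))\geq b+1$ for every $x\in C$. The degree of $N_0$ is less than $d$, so $N_0$ is special. It follows that $h^0(N_0)\geq b+1$, and we are done in this case too.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
Put $T=H^1(X,\cO_X)$. On $X^{[n]}$ there is an exact sequence
\begin{equation}\label{eq:N}
0\longrightarrow\cT\longrightarrow\cN\longrightarrow T\otimes\cO\longrightarrow0,\qquad\cO_X^{[n]}=\cO\oplus\cT.
\end{equation}
Suppose that $L$ is globally generated. By \eqref{eq:image1} with $l=1$, the inclusion $\cJ_{1,n}\otimes\Lambda_n\subset\Lambda_n$ has direct image $\bw nM_L\subset\bw nV\otimes\cO_X$. Taking cokernels, we recover Voisin's formula \cite{Voisin02}
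\begin{equation}\label{eq:voisin}
H^1\big(X,\bw{n-1}M_L\otimes L\big)\simeq H^1\big(X^{[n]},\Lambda_n\otimes\cO_X^{[n]}\big)=H^1\big(X^{[n]},\Lambda_n\otimes\cT\big).
\end{equation}

\subsection{The sufficient condition}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $2\leq n\leq p+2$. Then $d\geq3n+1$ and $\kappa(L)\geq n+3$. Since $n+1<d/2$, Proposition~\ref{prop:codimX} gives $\cZ_{n+1}(X)=\emptyset$. In particular, $L$ is very ample. The same proposition gives $\codim\cZ_{d-n-2}(X)\geq n+3$. Theorem~\ref{thm:vanishing}, applied to \eqref{eq:N}, shows that the group \eqref{eq:voisin} vanishes. We conclude by Proposition~\ref{prop:criterion}.
\end{proof}

\subsection{The necessary conditions}

\begin{lemma}\label{lem:middle}
Suppose that $\NS(X)=\mathbb Z[L]$, $n\geq3$ and $d\leq3n$. Then $H^j(X^{[n]},\Lambda_n(1))$ is nonzero for $j=n-1$ and zero for all other $j$.
\end{lemma}

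\begin{proof}
Let $K\subset X^{[n]}$ be the generalized Kummer variety, of dimension $2n-2$. Then $\NS(K)=\mathbb ZL\oplus\mathbb Z\delta$, where $\delta$ is the class of $\cO(-1)$. The sum is orthogonal for the Beauville--Bogomolov form, with $q(L)=2d$ and $q(\delta)=-2n$. The pullback of $\Lambda_n(1)$ by the finite \'etale map $X\times K\to X^{[n]}$ is the exterior product of an ample line bundle on $X$ and a line bundle $\ell$ of class $L-2\delta$ on $K$. It suffices to show that $\chi(\ell)\neq0$ and that $\ell$ has cohomology only in degree $n-1$.

The Riemann--Roch formula for $K$ \cite{Britze02} gives
\[
\chi(\ell)=n\binom{q(\ell)/2+n-1}{n-1}=n\binom{d-3n-1}{n-1},
\]
which is nonzero because $d-3n-1<0$.

Use $q$ to write curve classes as $aL-\frac b{2n}\delta$. Integral classes have $a,b\in\mathbb Z$. One extremal ray of the Mori cone is contracted by the Hilbert--Chow map and has $a=0$, $b<0$. The other has $a>0$. Every extremal ray of negative square has an integral generator of square at least $-n/2$; see \cite{Yoshioka16} and \cite[Section~2]{KLM19}. So the second ray has a generator with $a\geq1$ and
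\[
b^2\leq4dna^2+n^2\leq13n^2a^2.
\]
The class $\ell$ has $a=1$ and $b=4n$. Therefore neither $\ell$ nor $-\ell$ lies in the Mori cone, and $q(\ell,\cdot)$ takes both signs on ample classes. By Verbitsky's theorem \cite{Verbitsky07}, a line bundle with this property on an irreducible hyperk\"ahler manifold has cohomology only in the middle degree.
\end{proof}

\begin{proposition}\label{prop:failure}
Suppose that $\NS(X)=\mathbb Z[L]$ and $d\geq7$, and put $n=\lceil d/3\rceil$. Then $L$ does not satisfy Property $N_{n-2}$.
\end{proposition}

\begin{proof}
Here $n\geq3$ and $2n<3n-2\leq d\leq3n$. Proposition~\ref{prop:codimX} gives $\cZ_n(X)=\emptyset$ and $\codim\cZ_e(X)\geq n+1$, where $e=d-n$. For $1\leq l\leq n-1$, Proposition~\ref{prop:surjective} applies, and $\sA_l$ has no cohomology in positive degrees by \eqref{eq:two}. Hence
\begin{gather}
\sH^j(l)=0\qquad\text{for }0\leq l\leq n-1\text{ and }j>l,\label{eq:above}\\
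h^0(\sA_{n-1})=h^0(\sA_0)+\sum_{l=1}^{n-1}\dim\sH^l(l).\label{eq:sum}
\end{gather}
For each $i$, the sequence \eqref{eq:N} gives an exact complex
\begin{equation}\label{eq:koszul}
0\to\bw i\cT\to\bw i\cN\to\bw{i-1}\cN\otimes T\to\cdots\to\Sym^iT\otimes\cO\to0.
\end{equation}

We claim that $\sH^{l+1}(l)=0$ for all $l\geq n$. For $l>n+1$ this is trivial. For $l=n+1$ it follows from Lemma~\ref{lem:middle}, since $\det\cN=\det\cT=\cO(1)$. The bundle $\bw n\cN$ is an extension of $\bw{n-2}\cT$ by $\cO(1)\otimes T$. So the case $l=n$ follows from Lemma~\ref{lem:middle}, together with \eqref{eq:above} and \eqref{eq:koszul} for $i=n-2$.

By the claim and \eqref{eq:les}, we have $h^0(\sA_{n-1})\leq h^0(\sA_e)$. Proposition~\ref{prop:reflection} with $v=0$ gives $h^0(\sA_e)\leq h^0(\sA_0)$. Thus \eqref{eq:sum} shows that $\sH^l(l)=0$ for $1\leq l\leq n-1$.

Now take $i=n-1$ in \eqref{eq:koszul} and twist by $\Lambda_n$. By these vanishings, $H^{n-1}(\Lambda_n(1))$ is a quotient of the cokernel of
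\[
H^0(\Lambda_n\otimes\cN)\otimes\Sym^{n-2}T\longrightarrow H^0(\Lambda_n)\otimes\Sym^{n-1}T.
\]
By Lemma~\ref{lem:middle}, this cokernel is nonzero. Hence $H^0(\Lambda_n\otimes\cN)\to H^0(\Lambda_n)\otimes T$ is not surjective, and $H^1(\Lambda_n\otimes\cT)\neq0$. The assertion follows from \eqref{eq:voisin} and Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Suppose that $L$ satisfies Property $N_p$. We first show that $\cZ_m(X)=\emptyset$ for $m\leq p+2$. Otherwise take a dependent subscheme of minimal length $m$. It spans a linear space $\Pi$ of dimension $m-2\leq p$. An integral curve in $X\cap\Pi$ would be irrational, so a hyperplane section of it would contain a shorter dependent subscheme. Hence $X\cap\Pi$ is finite. By \cite[Theorem~1.1]{EGHP05}, Property $N_p$ bounds the length of such a finite intersection by $\dim\Pi+1$. This is a contradiction.

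Let $A+D\in|L|$, with $D^2\leq A^2$. If $D^2=0$, then $X$ contains an elliptic curve of degree at most $L\cdot D=A\cdot D$, and its hyperplane sections are dependent. If $D^2>0$, take a general $\alpha\in\widehat X$ and translates $A',D'$ of $A,D$ with classes $A+\alpha$ and $D-\alpha$. As $A$, $D$ and $A+D$ are ample, the relative translation is general. So $W=A'\cap D'$ is finite of length $A\cdot D$. Its Koszul resolution gives $H^1(L\otimes I_W)\simeq H^2(\cO_X)\neq0$. In both cases $A\cdot D\geq p+3$.

Finally, let $L$ be primitive. Property $N_0$ requires $\binom{d+1}2\geq4d$, so $d\geq7$. Property $N_p$ is open, and the moduli space of surfaces of type $(1,d)$ is irreducible. Hence Property $N_p$ also holds on a surface of this type with Picard rank one. Proposition~\ref{prop:failure} gives $p\leq\lceil d/3\rceil-3$, which means $d\geq3p+7$.
\end{proof}

Corollary~\ref{cor:index} follows at once from Theorem~\ref{thm:main}.

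\subsection{The elliptic-curve criterion}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
A hyperplane section of an elliptic curve is dependent. So the condition on elliptic curves is necessary, by the first paragraph of the preceding proof.

Conversely, assume this condition and let $2\leq n\leq p+2$. Then $d\geq3n+3$ and $\kappa(L)\geq n+1$, so $\cZ_n(X)=\emptyset$ by Proposition~\ref{prop:codimX}. Let $C\in|L\otimes\alpha|$ be general, and consider the sequence
\begin{equation}\label{eq:adjunction}
0\longrightarrow\cO_X\longrightarrow\cO_X(C)\longrightarrow\omega_C\longrightarrow0.
\end{equation}
It gives a surjection $H^0(\omega_C)\to T$. Since $\cO_X(C)$ is a translate of $L$, the kernel of this surjection separates all divisors of degree $n$. Thus Section~\ref{sec:vanishing} applies to $S=C$, and its bundle $\cN\subset H^0(\omega_C)\otimes\cO$ surjects onto $T\otimes\cO$.

By Proposition~\ref{prop:codimC}, we have $\cZ_{n+2}(C)=\emptyset$ and $\codim\cZ_{d-n-2}(C)\geq n+3$. Theorem~\ref{thm:vanishing} therefore shows that $\sH^0(1)\to\bw nV\otimes T$ is surjective and that $\sH^1(1)=0$. We have $\sA_1=R\Gamma(C,\bw nM_L\otimes\omega_C)[1]$, so these statements say that
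\begin{itemize}
\item[(i)] the map $H^0(C,\bw nM_L\otimes\omega_C)\to\bw nV\otimes T$ is surjective;
\item[(ii)] $h^1(C,\bw nM_L\otimes\omega_C)\leq\binom dn$.
\end{itemize}

Tensor \eqref{eq:adjunction} by $\bw nM_L$. By (i), the map $H^1(X,\bw nM_L)\to\bw nV\otimes H^1(\cO_X)$ is surjective. The group $H^2(X,\bw nM_L(C))$ is dual to $H^0(\bw{d-1-n}M_L\otimes\alpha^{-1})=0$. So (ii) gives $h^2(X,\bw nM_L)\leq\binom dn$. The map $H^2(X,\bw nM_L)\to\bw nV\otimes H^2(\cO_X)$ is surjective, because its cokernel is dual to $H^0(\bw{d-n}M_L)=0$. It is therefore bijective. Now \eqref{eq:wedge} gives $H^1(\bw{n-1}M_L\otimes L)=0$, and Proposition~\ref{prop:criterion} gives Property $N_p$.

It remains to check the last assertion. We have $\frac14(p+6)^2\geq3p+9$. Suppose that $A+D\in|L|$, with $A^2=2a>0$, $D^2=2b>0$ and $k=A\cdot D\leq p+4$. The Hodge index theorem gives $4ab\leq k^2$. Hence
\[
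d=a+b+k\leq1+ab+k\leq\tfrac14(k+2)^2\leq\tfrac14(p+6)^2.\qedhere
\]
\end{proof}

\section{Examples and complements}\label{sec:examples}

\begin{example}\label{ex:24}
Let $\NS(X)=\mathbb Z[M]$ with $M^2=4$, and put $L=M^{\otimes2}$. Then $d=8$ and $\kappa(L)=4$. This line bundle is not projectively normal \cite[Lemma~6]{Ohbuchi93}; it is the exception in \cite[Theorem~1.2(1)]{LSW26}. So for $p=0$ the hypothesis $\kappa(L)\geq p+5$ of Theorem~\ref{thm:main}(1) cannot be weakened.
\end{example}

\begin{example}\label{ex:theta}
Let $\NS(X)=\mathbb Z[\Theta]$ for a principal polarization $\Theta$, and put $L=\cO_X(t\Theta)$ with $t\geq4$. Then $d=t^2$ and $\kappa(L)=2t-2$. By Theorem~\ref{thm:main}, Property $N_{2t-7}$ holds and Property $N_{2t-4}$ fails. For comparison, Pareschi's theorem \cite{Pareschi00} gives Property $N_{t-3}$.

The surface contains no elliptic curve, and for $p=2t-4$ we have $d=\frac14(p+4)^2$. Thus the coefficient $\frac14$ in Theorem~\ref{thm:elliptic} is optimal. In particular, any criterion with a linear bound on $d$ must take account of curves of higher genus.
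\end{example}

\begin{remark}\label{rem:open}
Suppose that $d\geq3p+7$. Theorems~\ref{thm:main} and~\ref{thm:elliptic} decide Property $N_p$ except in two situations, in both of which $\kappa(L)\in\{p+3,p+4\}$:
\begin{itemize}
\item[(i)] $\kappa^+(L)\leq p+4$;
\item[(ii)] $d\in\{3p+7,3p+8\}$.
\end{itemize}
To settle them by our method, one would have to control the local cohomology group $H^2_{\cZ}(\mathcal F)$ in the proof of Proposition~\ref{prop:reflection}. We have not done this. We have also not proved that $d\geq3p+7$ is necessary for every nonprimitive polarization. It is natural to ask whether, for $p\geq1$, Property $N_p$ is always equivalent to the two inequalities $d\geq3p+7$ and $\kappa(L)\geq p+3$.
\end{remark}

\end{document}
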